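\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title{The David--Semmes problem for the double layer potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\R^n$ be an Ahlfors regular domain and let $K$ be the harmonic double layer potential on its boundary. It is known that $K$ is bounded on $L^p$ when $\partial\Omega$ is uniformly rectifiable. We prove that the converse is true for $n=2$ and false for every $n\ge3$. In the plane we characterise the boundedness of $K$ by Menger curvature, for all bounded sets of finite perimeter. We also show that the converse holds for uniform domains in $\R^3$.
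\end{abstract}

\maketitle

\section{Introduction and statement of main results}

Much of the geometry of a boundary is encoded in the singular integrals defined on it, and the oldest of these is the double layer potential. Let $\Omega\subset\R^n$ be a bounded set of finite perimeter, with reduced boundary $\partial^*\Omega$, outer unit normal $\nu$ and surface measure $\sigma=\cH^{n-1}|_{\partial^*\Omega}$. The double layer potential is
$$Kf=\lim_{\varepsilon\to0}K_\varepsilon f,\qquad K_\varepsilon f(x)=\frac1\omega\int_{|x-y|>\varepsilon}\frac{\langle y-x,\nu(y)\rangle}{|x-y|^n}f(y)\,d\sigma(y),$$
where $\omega$ is the area of the unit sphere. Kr\'al \cite{Kr} and Burago and Maz'ya \cite{BM} found the exact geometric condition under which it acts on continuous functions. Its boundedness on $L^p(\sigma)$, $1<p<\infty$, follows from the work of Coifman, McIntosh and Meyer \cite{CMM} for Lipschitz boundaries, and from that of David \cite{Da} for uniformly rectifiable boundaries. Uniform rectifiability has since become the standing hypothesis for the method of layer potentials, see Hofmann, Mitrea and Taylor \cite{HMT}.

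For the vector Riesz transform $R=(R_1,\dots,R_n)$, whose kernel is $(x-y)/|x-y|^n$, David and Semmes asked whether this hypothesis is necessary. The answer was given by Mattila, Melnikov and Verdera for $n=2$, and by Nazarov, Tolsa and Volberg for all $n$.

\smallskip
\noindent{\bf Theorem A} (\cite{Da,MMV,NToV}){\bf.} {\it Let $\Sigma\subset\R^n$ be an Ahlfors regular set of dimension $n-1$. The truncations of $R$ are uniformly bounded on $L^2(\cH^{n-1}|_\Sigma)$ if and only if $\Sigma$ is uniformly rectifiable. In that case they are uniformly bounded on $L^p(\cH^{n-1}|_\Sigma)$ for all $1<p<\infty$.}
\smallskip

We study the same problem for $K$. By an \emph{Ahlfors regular domain} we mean a bounded open set $\Omega$ such that $\partial\Omega$ is Ahlfors regular and $\cH^{n-1}(\partial\Omega\setminus\partial^*\Omega)=0$. \emph{If $K$ is bounded on $L^2(\sigma)$ for such a domain, must $\partial\Omega$ be uniformly rectifiable?}

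To our knowledge this has not been decided in any dimension. The transpose of $K$ is $\omega^{-1}\langle\nu,R\rangle$, so the hypothesis controls just one component of $R$, in a direction which depends only measurably on the point. The kernel is not antisymmetric, and it has no regularity in one of its variables. The converse theorems known to us concern the full vector transform or a fixed convolution kernel; see \cite{CMPT,HMM,Ho} and the survey \cite{To2}.

One step of our planar argument adapts the way in which Chen, Duong, Li and Wu \cite{CDLW}, building on \cite{DLLWW}, bound the commutator of a single Riesz transform from below. They find a sector on which the kernel has one sign and full size, and they test on sets cut out by a median. We use this test to bound the density of $\sigma$. We also divide the directions of $\nu$ into sectors. On each piece $\langle\nu,R\rangle$ is close to a single Riesz transform, and a Riesz transform commutator controls the interaction of the pieces.

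Let $c(x,y,z)$ be the reciprocal of the radius of the circle through $x,y,z\in\R^2$. For a Borel set $E$ of finite length put
$$c^2(E)=\iiint_{E^3}c(x,y,z)^2\,d\cH^1d\cH^1d\cH^1,\qquad \kappa(E)=\sup_Q\Big(\frac{c^2(E\cap Q)}{\cH^1(E\cap Q)}\Big)^{1/2},$$
where $Q$ ranges over the squares with $\cH^1(E\cap Q)>0$. Our first result is a lower bound for the Riesz transform along an arbitrary field of directions.

\begin{theorem}\label{thm0}
Let $\Gamma\subset\R^2$ be a rectifiable Borel set of finite length, let $\sigma=\cH^1|_\Gamma$, and let $\xi$ be a Borel field of unit vectors on $\Gamma$. For $1<p<\infty$ the operator $T_\xi f=\xi_1R_1f+\xi_2R_2f$ satisfies
$$1+\|T_\xi\|_{L^p(\sigma)\to L^p(\sigma)}\approx1+\kappa(\Gamma),$$
with constants depending only on $p$.
\end{theorem}

For constant $\xi$ and measures of linear growth this goes back to the symmetrisation method of Melnikov and Verdera \cite{MV}, see also \cite{CMPT}. The choice $\xi=\nu$ answers the question in the plane, and no regularity of $\sigma$ has to be assumed.

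\begin{theorem}\label{thm1}
Let $\Omega\subset\R^2$ be a bounded set of finite perimeter and let $1<p<\infty$. Then
$$1+\|K\|_{L^p(\sigma)\to L^p(\sigma)}\approx1+\kappa(\partial^*\Omega),$$
with constants depending only on $p$. If $\Omega$ is an Ahlfors regular domain, then $K$ is bounded on $L^p(\sigma)$ if and only if $\partial\Omega$ is uniformly rectifiable.
\end{theorem}

In every other dimension the answer is negative.

\begin{theorem}\label{thm2}
For each $n\ge3$ there is a connected Ahlfors regular domain $\Omega\subset\R^n$ such that $\partial\Omega$ is not uniformly rectifiable, while
$$\sup_{\varepsilon>0}\|K_\varepsilon\|_{L^p(\sigma)\to L^p(\sigma)}<\infty\qquad\text{for all }1<p<\infty.$$
\end{theorem}

In $\R^3$ the converse is restored by quantitative connectedness.

\begin{theorem}\label{thm3}
Let $\Omega\subset\R^3$ be an Ahlfors regular domain which is uniform, and let $1<p<\infty$. The following are equivalent:

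{\rm(i)} $K$ is bounded on $L^p(\sigma)$;

{\rm(ii)} $\Omega$ is a chord-arc domain;

{\rm(iii)} $\partial\Omega$ is uniformly rectifiable.
\end{theorem}

The closest earlier result is that of Hofmann, Martell and Mayboroda \cite{HMM}, who proved that the boundary of a uniform domain is uniformly rectifiable when it is Ahlfors regular and the whole vector $R$ is bounded. Our proof uses reflectionless measures and an extremal argument of the kind developed by Jaye and Nazarov \cite{JN}. We do not know whether Theorem \ref{thm3} holds for $n\ge4$.

Section 2 collects the definitions and the known results that we use. In Section 3 we establish the lower bound along a direction field and deduce Theorem \ref{thm1}. Section 4 contains the example for Theorem \ref{thm2}, and Section 5 treats uniform domains. A lemma on reflectionless measures is proved in the appendix.

\medskip
{\bf Notation:} We write $a\lesssim b$ if $a\le Cb$, and $a\approx b$ if $a\lesssim b\lesssim a$. The constant $C$ may depend on $n$ and $p$, and in Section 5 and the appendix also on $\Omega$. The indicator of $E$ is $\one_E$ and its Lebesgue measure is $|E|$. The exponent conjugate to $p$ is $p'$. Transposes are taken for the bilinear pairing $\int fg\,d\sigma$.

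\section{Preliminaries on singular integrals and rectifiable sets}

A measure $\mu$ on $\R^n$ is \emph{upper regular} with constant $L$ if $\mu(B(x,r))\le Lr^{n-1}$ for all $x$ and $r$. A closed set $\Sigma$ is \emph{Ahlfors regular} if $\cH^{n-1}(\Sigma\cap B(x,r))\approx r^{n-1}$ for $x\in\Sigma$ and $0<r<\diam\Sigma$. For such $x,r$ and $0<\delta<1$, a covering argument gives
\begin{equation}\label{nbhd}
|\{X\in B(x,r):\dist(X,\Sigma)\le\delta r\}|\le C_\Sigma\,\delta r^n.
\end{equation}
For uniform rectifiability we refer to \cite{DS}. We recall from there that a uniformly rectifiable set satisfies the \emph{weak geometric lemma}. Namely, let $\beta(x,r)$ be the infimum over all hyperplanes $P$ of $r^{-1}\sup_{y\in\Sigma\cap B(x,r)}\dist(y,P)$. Then for each $\delta>0$ and each ball $B$ of radius $t$ centred on $\Sigma$,
\begin{equation}\label{wgl}
\int_0^t\cH^{n-1}\big(\{x\in\Sigma\cap B:\beta(x,r)>\delta\}\big)\frac{dr}r\le C_{\Sigma,\delta}\,t^{n-1}.
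\end{equation}

\begin{definition}
A domain $\Omega$ is uniform if there is $A\ge1$ such that any $X,Y\in\Omega$ are joined by a curve in $\Omega$, of length at most $A|X-Y|$, whose points $Z$ satisfy $\dist(Z,\partial\Omega)\ge A^{-1}\min(|Z-X|,|Z-Y|)$.

A uniform Ahlfors regular domain is a chord-arc domain if there is $c>0$ such that $B(x,r)\setminus\Omega$ contains a ball of radius $cr$ whenever $x\in\partial\Omega$ and $0<r<\diam\Omega$.
\end{definition}

If $X$ and $Y$ are at distance at least $\delta$ from $\partial\Omega$, then the whole curve is at distance at least $\delta/(2A)$ from $\partial\Omega$. The boundary of a chord-arc domain is uniformly rectifiable \cite{DJ}.

Put $k(z)=z/|z|^n$. For a measure $\lambda$ let
$$R_\varepsilon\lambda(x)=\int_{|x-y|>\varepsilon}k(x-y)\,d\lambda(y),\qquad R_*\lambda=\sup_{\varepsilon>0}|R_\varepsilon\lambda|.$$
If $\sigma$ is $\cH^{n-1}$ restricted to a rectifiable set of finite measure and $f\in L^1(\sigma)$, then $Rf=\lim_{\varepsilon\to0}R_\varepsilon(f\sigma)$ exists $\sigma$-a.e. \cite[Chapter 20]{Ma}. In particular
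\begin{equation}\label{KR}
Kf=-\frac1\omega\sum_{j=1}^nR_j(\nu_jf)
\end{equation}
is defined for every bounded set of finite perimeter.

Fix a smooth, radial, radially non-increasing function $\chi$ with $\one_{B(0,1)}\le\chi\le\one_{B(0,2)}$, and set
$$k_{s,t}(z)=\big(\chi(z/t)-\chi(z/s)\big)k(z),\qquad k^v_{s,t}=\langle v,k_{s,t}\rangle\qquad(0<s<t,\ v\in\R^n).$$
This kernel is odd, is supported in $\{s\le|z|\le2t\}$, and satisfies $|\nabla k_{s,t}(z)|\lesssim|z|^{-n}$. Also $k_{s,t}+k_{t,u}=k_{s,u}$ and $|k_{s,t}*\lambda|\le2R_*\lambda$. If $\mu$ is upper regular with constant $L$, then
\begin{equation}\label{grad}
|\nabla(k_{s,t}*\mu)|\lesssim L/s\quad\text{on }\R^n.
\end{equation}

We use three known estimates. In each of them $1<p<\infty$, and $\mu$ is upper regular with constant $L$.

\begin{lemma}[\cite{CMM}, {\cite[Part III]{Da}}]\label{lem graph}
Let $\Sigma$ be a rotated graph of a $1$-Lipschitz function on $\R^{n-1}$. Then $f\mapsto R_*(f\cH^{n-1}|_\Sigma)$ is bounded from $L^p(\cH^{n-1}|_\Sigma)$ to $L^p(\mu)$, with a bound depending only on $n,p,L$.
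\end{lemma}

\begin{lemma}[\cite{NTV}, {\cite[Chapter 2]{To1}}]\label{lem T1}
Let $|v|=1$ and suppose that $|k^v_{s,t}*\mu|\le L'$ on $\supp\mu$. Then $f\mapsto k^v_{s,t}*(f\mu)$ is bounded on $L^p(\mu)$, with a bound depending only on $n,p,L,L'$.
\end{lemma}

\begin{lemma}[{\cite[Chapters 2 and 3]{To1}}]\label{lem curv}
Let $n=2$ and $\mu=\cH^1|_E$, where $\cH^1(E)<\infty$ and $\kappa(E)\le L$. Then $\|R_*(f\mu)\|_{L^p(\mu)}\le C_pL\|f\|_{L^p(\mu)}$.
\end{lemma}

Lemma \ref{lem T1} is the non-homogeneous $T1$ theorem for an odd kernel. Lemma \ref{lem curv} is the curvature form of the $T1$ theorem for the Cauchy transform; the linear dependence on $L$ comes from applying that theorem to $\mu/L$.

\begin{definition}
A set is tame if it is a finite union of pairwise disjoint compact sets, each contained in a rotated graph of a $1$-Lipschitz function.
\end{definition}

Up to a null set, every rectifiable Borel set of finite measure is the union of an increasing sequence of tame sets. By Lemma \ref{lem graph}, on a tame set $F$ the truncations of $R$ converge strongly in every $L^p(F)$, $1<p<\infty$. Hence each $R_j$ is bounded on $L^p(F)$ and has transpose $-R_j$. If $F\subset\partial^*\Omega$, then \eqref{KR} gives
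\begin{equation}\label{transpose}
\|\langle\nu,R\rangle\|_{L^{p'}(F)\to L^{p'}(F)}\le\omega\|K\|_{L^p(\sigma)\to L^p(\sigma)}.
\end{equation}

\section{Lower bound for the Riesz transform along a direction field and proofs of Theorems \ref{thm0} and \ref{thm1}}

In this section $n=2$, and $\Gamma,\sigma,\xi$ are as in Theorem \ref{thm0}. We identify $\R^2$ with $\mathbb C$ and put $\cC=R_1+iR_2$ and $\overline\cC=R_1-iR_2$. The kernel of $\cC$ is $1/(\bar x-\bar y)$, and for real $f$ the number $\cC f$ represents the vector $Rf$.

The first lemma is the computation of \cite{MV}. We include it because we need an error term which does not involve the growth constant of $\sigma$.

\begin{lemma}\label{lem sym}
If $E$ is a Borel subset of a tame set $F\subset\Gamma$, then
$$\Big|\int_E(\cC\one_E)^2d\sigma\Big|\le36\sigma(E),\qquad\Big|\int_E|\cC\one_E|^2d\sigma-\frac16c^2(E)\Big|\le36\sigma(E).$$
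\end{lemma}

\begin{proof}
The pieces of $F$ are at positive distance from each other. So there is $r_0>0$ such that $\sigma(F\cap\overline B(y,r))\le3r$ for $y\in F$ and $r\le r_0$. Truncate $\cC$ at $\varepsilon<r_0$, and write each integral as a triple integral over the $(x,y,z)\in E^3$ with $|x-y|>\varepsilon$ and $|x-z|>\varepsilon$.

The part where also $|y-z|>\varepsilon$ is invariant under permutations of the variables. Summing over the six permutations, we have
$$\sum\frac1{(\bar x-\bar y)(\bar x-\bar z)}=0,\qquad\sum\frac1{(\bar x-\bar y)(x-z)}=c(x,y,z)^2,$$
the second formula being Melnikov's identity. This part therefore contributes $0$ to the first integral, and its contribution to the second increases to $c^2(E)/6$ as $\varepsilon\to0$.

On the part where $|y-z|\le\varepsilon$ we have $|x-y|\le2|x-z|$. Its contribution is at most
$$\int_E3\varepsilon\int_{F\cap\{|x-y|>\varepsilon\}}\frac{2\,d\sigma(x)}{|x-y|^2}\,d\sigma(y)\le6\varepsilon\Big(\frac6\varepsilon+\frac{\sigma(F)}{r_0^2}\Big)\sigma(E)$$
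in modulus. Let $\varepsilon\to0$.
\end{proof}

Next we apply the sector and median test.

\begin{lemma}\label{lem sector}
Let $G\subset\Gamma$ be a Borel set. Then $\sigma(G\cap Q)\le16(\kappa(G)+6)\ell$ for every square $Q$ of side $\ell$. Consequently, for $1<p<\infty$ and $f\in L^p(G)$,
$$\|R_*(f\sigma|_G)\|_{L^p(G)}\lesssim(1+\kappa(G))\|f\|_{L^p(G)}.$$
\end{lemma}

\begin{proof}
Let $F\subset G\cap Q$ be tame. Only countably many lines have positive measure, so we can choose orthogonal coordinates in which all lines parallel to the axes are $\sigma$-null. Let $a_1,a_2$ be medians of the two coordinates with respect to $\sigma|_F$, and divide $F$ by the four open quadrants with vertex $(a_1,a_2)$. Any two adjacent parts have total measure $\sigma(F)/2$. Hence two opposite parts $E_+$ and $E_-$ have the same measure $m\ge\sigma(F)/4$.

For $x\in E_+$ and $y\in E_-$ the vector $x-y$ lies in a fixed sector of aperture $\pi/2$. If $v$ is its unit bisector, then
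$$\langle v,k(x-y)\rangle\ge\frac1{\sqrt2|x-y|}\ge\frac1{2\ell}.$$
Put $E=E_+\cup E_-$. Since $\int_{E_+}R\one_{E_+}d\sigma=0$, the Cauchy--Schwarz inequality and Lemma \ref{lem sym} give
\begin{align*}
\frac{m^2}{2\ell}\le\int_{E_+}\langle v,R\one_E\rangle\,d\sigma&\le m^{1/2}\Big(\frac16c^2(E)+36\sigma(E)\Big)^{1/2}\\
&\le m^{1/2}(\kappa(G)+6)\,\sigma(G\cap Q)^{1/2}.
\end{align*}
Thus $\sigma(F)^{3/2}\le16\ell(\kappa(G)+6)\sigma(G\cap Q)^{1/2}$. Letting $F$ exhaust $G\cap Q$ proves the first assertion. The second follows from Lemma \ref{lem curv}.
\end{proof}

The third lemma shows that $T_\xi$ controls a commutator of the full transform.

\begin{lemma}\label{lem comm}
Let $F\subset\Gamma$ be tame, let $a=\|T_\xi\|_{L^2(F)\to L^2(F)}$, and let $b=\bar\xi^{\,2}$. For every smooth function $\varphi$ on the unit circle,
$$\|[\varphi(b),\cC]\|_{L^2(F)\to L^2(F)}\le4a\sum_{m\in\mathbb Z}|m|\,|\widehat\varphi(m)|.$$
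\end{lemma}

\begin{proof}
We have $2T_\xi=\bar\xi\,\cC+\xi\,\overline\cC$, and its transpose is $2T_\xi^t=-\cC\bar\xi-\overline\cC\xi$. Therefore
$$2\bar\xi\,T_\xi+2T_\xi^t\,\bar\xi=(b\,\cC+\overline\cC)-(\cC b+\overline\cC)=[b,\cC],$$
and so $\|[b,\cC]\|\le4a$. As $|b|=1$, the Leibniz rule gives $\|[b^m,\cC]\|\le4|m|a$ for all $m\in\mathbb Z$. Now expand $\varphi$ in its Fourier series.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm0}]
The upper bound for $T_\xi$ is contained in Lemma \ref{lem sector}. For the lower bound fix a tame set $F\subset\Gamma$, and let $a$ and $b$ be as in Lemma \ref{lem comm}. Choose, independently of all the data, finitely many unit complex numbers $v_j$ and real smooth functions $\varphi_j$ on the unit circle such that $\sum_j\varphi_j^2=1$ and $\varphi_j$ is supported in $\{\zeta:|\zeta-\bar v_j^2|\le1/4\}$. Put
$$F_j=\{x\in F:|b(x)-\bar v_j^2|\le1/4\}.$$

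{\bf Step 1: one sector of directions.} On $F_j$ we have $|\xi-v_j||\xi+v_j|\le1/4$, and the larger factor is at least $1$. So $\xi$ is within $1/4$ of $v_j$ or of $-v_j$. Let $E\subset F_j$ be a Borel set and let $w=\cC\one_E$. On $E$,
$$|w|^2=2\langle v_j,w\rangle^2-\operatorname{Re}(\bar v_j^2w^2),\qquad|\langle v_j,w\rangle|\le|T_\xi\one_E|+\frac14|w|.$$
The first estimate of Lemma \ref{lem sym} yields
$$\int_E|w|^2d\sigma\le4a^2\sigma(E)+\frac14\int_E|w|^2d\sigma+36\sigma(E).$$
The integral is finite because $F$ is tame, so it can be absorbed. The second estimate of Lemma \ref{lem sym} then gives $c^2(E)\lesssim(1+a)^2\sigma(E)$. Hence $\kappa(F_j)\lesssim1+a$, and by Lemma \ref{lem sector},
\begin{equation}\label{piece}
\|\cC\|_{L^2(F_j)\to L^2(F_j)}\lesssim1+a.
\end{equation}

{\bf Step 2: all directions.} On $L^2(F)$ we have
$$\cC=\sum_j\varphi_j(b)\,\cC\,\varphi_j(b)+\sum_j\varphi_j(b)\,[\varphi_j(b),\cC].$$
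Since $\varphi_j(b)$ vanishes outside $F_j$, \eqref{piece} and Lemma \ref{lem comm} show that $\cC$ has norm $\lesssim1+a$ on $L^2(F)$. By Lemma \ref{lem sym},
\begin{equation}\label{kappaF}
1+\kappa(F)\lesssim1+a<\infty.
\end{equation}

{\bf Step 3: the exponent $p$.} Let $a_p$ be the norm of $T_\xi$ on $L^p(\sigma)$. By Lemma \ref{lem sector}, its norm on $L^{p'}(F)$ is $\lesssim1+\kappa(F)$. The Riesz--Thorin theorem gives $a^2\lesssim a_p(1+\kappa(F))$. Together with \eqref{kappaF} this implies $\kappa(F)\lesssim1+a_p$, uniformly in $F$. Letting $F$ exhaust $\Gamma$ and using monotone convergence in each square, we obtain $\kappa(\Gamma)\lesssim1+a_p$.
\end{proof}

\begin{remark}
In Step 2 one could instead use the theorem that the Cauchy transform is bounded for a sum of two measures if it is bounded for each, see \cite[Chapter 2]{To1}. The commutator identity makes this unnecessary.
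\end{remark}

\begin{proof}[Proof of Theorem \ref{thm1}]
By \eqref{KR} and Lemma \ref{lem sector}, $\|K\|_{L^p(\sigma)\to L^p(\sigma)}\lesssim1+\kappa(\partial^*\Omega)$. Conversely, apply Theorem \ref{thm0} to a tame set $F\subset\partial^*\Omega$, with $\xi=\nu$ and the exponent $p'$. In view of \eqref{transpose}, $\kappa(F)\lesssim1+\|K\|_{L^p(\sigma)\to L^p(\sigma)}$, and we let $F$ exhaust $\partial^*\Omega$.

In particular, if $K$ is bounded on $L^p(\sigma)$, then the truncations of $R$ are uniformly bounded on $L^2(\sigma)$ by Lemma \ref{lem sector}. The last assertion now follows from Theorem A and \eqref{KR}.
\end{proof}

\section{Boundedness of the double layer potential without uniform rectifiability}

Let $n\ge3$. On a vertical cylinder over a Cantor set, the vertical component of the Riesz transform cancels by symmetry. We approximate such a cylinder by thin horizontal plates, so that $K$ sees almost nothing but this component.

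Let $E_N\subset[0,1]^2$ be the $N$th generation of the four-corner Cantor set, $N\ge1$. It consists of $4^N$ closed squares $S$ of side $\ell=4^{-N}$. Put $\tau=\ell^2$. A \emph{plate} is a box
$$S\times[0,1]^{n-3}\times[j\ell,j\ell+\tau],\qquad j\in\mathbb Z,$$
where the middle factor is absent if $n=3$. Let $P_N\subset[0,1]^n$ be the union of the plates with $0\le j<4^N$.

\begin{lemma}\label{lem plates}
The following hold with constants independent of $N$.

{\rm(i)} $\partial P_N$ is Ahlfors regular.

{\rm(ii)} The operators $K_\varepsilon$ of $P_N$ are uniformly bounded on $L^p(\partial P_N)$, $1<p<\infty$.

{\rm(iii)} There are $c,C>0$ such that $\beta(x,r)\ge c$ for $x\in\partial P_N$ and $C\ell\le r\le1$.
\end{lemma}

\begin{proof}
(i) Let $\mu$ be the surface measure on the boundaries of all the plates, $j\in\mathbb Z$. Let $Z$ be the union of their faces which are not orthogonal to $e_n$. Distinct plates are at distance at least $3\ell/4$, so a ball of radius $r<\ell/4$ meets at most one of them. A ball of radius $r\ge\ell/4$ meets $O((r/\ell)^2)$ plates. Each contributes $O(\ell^2r^{n-3})$ to its measure, of which $O(\ell\tau r^{n-3})$ comes from $Z$. Thus $\mu$ is upper regular, and
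\begin{equation}\label{rim}
\mu(Z\cap B(x,r))\lesssim4^{-N}r^{n-1}\qquad(r\ge\ell/4).
\end{equation}

For the lower bound let $x\in\partial P_N$, and fix a large constant $C=C(n)$. If $r\le2\tau$, a face containing $x$ meets $B(x,r)$ in measure $\gtrsim r^{n-1}$. If $2\tau<r\le C\ell$, a horizontal face of the same plate does so. If $C\ell<r\le\sqrt n$, then $B(x,r)$ meets $\gtrsim(r/\ell)^2$ horizontal faces of $P_N$ in measure $\gtrsim\ell^2r^{n-3}$ each.

(ii) Let $t=\sqrt n$; we may assume $\varepsilon<t$. Replacing the sharply truncated kernel by $k_{\varepsilon,t}$ produces an error dominated by the centred maximal function. It therefore suffices to estimate
$$f\mapsto\sum_{i=1}^nk^{e_i}_{\varepsilon,t}*(\nu_if\mu)$$
for $f$ supported on $\partial P_N$. If $\varepsilon<\ell/4$, the kernel $k_{\varepsilon,\ell/4}$ acts on each plate separately. The boundary of a plate lies in $2n$ hyperplanes, so this part is bounded by Lemma \ref{lem graph}. We are left with $k_{s,t}$, where $s=\max(\varepsilon,\ell/4)\ge\tau$.

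Consider first $i=n$. The measure $\mu$ is invariant under reflection in each hyperplane $\{x_n=j\ell+\tau/2\}$, and $k^{e_n}_{s,t}$ is odd in the last variable. Hence $k^{e_n}_{s,t}*\mu$ vanishes on these hyperplanes. Every point of $\supp\mu$ is within $\tau/2$ of one of them, so $|k^{e_n}_{s,t}*\mu|\lesssim\tau/s\le1$ on $\supp\mu$ by \eqref{grad}. Lemma \ref{lem T1} bounds this term.

For $i<n$ the function $\nu_i$ is supported on $Z$. The range $s\le|x-y|\le2t$ consists of $O(N)$ dyadic annuli, so \eqref{rim} and upper regularity give
$$\sup_x\int_Z|k_{s,t}(x-y)|\,d\mu(y)\lesssim N4^{-N},\qquad\sup_y\int|k_{s,t}(x-y)|\,d\mu(x)\lesssim N.$$
By Schur's test these terms have norm $\lesssim N4^{-N/p'}\lesssim1$.

(iii) Let $1\le i\le N$. The first two coordinates of $x$ lie in a square of generation $i$, and its four corners belong to $E_N$. Moreover $4^{-i}$ is a multiple of $\ell$. So the bottom faces of $P_N$ contain all the vertices of a cube of side $4^{-i}$ at distance $O(4^{-i})$ from $x$. Every hyperplane is at distance at least $4^{-i}/2$ from one of these vertices. Choose $i$ with $4^{-i}$ comparable to $r/C$.
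\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Put
$$P_N'=2^{-N}\Big(e_1+\frac1{10\sqrt n}P_N\Big),\qquad\Omega=(-1,1)^n\setminus\Big(\{0\}\cup\bigcup_{N\ge1}P_N'\Big).$$
We have removed from the cube a point and disjoint closed boxes which accumulate only at that point. So $\Omega$ is open and connected. Apart from the origin and the edges of the boxes and of the cube, all boundary points belong to $\partial^*\Omega$.

The set $P_N'$ lies in the closed ball of centre $2^{-N}e_1$ and radius $2^{-N}/10$, and $\sigma(\partial P_N')\approx2^{-N(n-1)}$. Upper regularity of $\sigma$ follows from Lemma \ref{lem plates}(i) by summing a geometric series. The same lemma gives lower regularity at $x\in\partial P_N'$ for $r\le4\cdot2^{-N}$. For larger $r\le1$, and for $x=0$, the ball $B(x,r)$ contains a whole copy $P'_{N'}$ of diameter comparable to $r$. Hence $\Omega$ is an Ahlfors regular domain.

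By scale invariance and Lemma \ref{lem plates}(ii), the blocks of $K_\varepsilon$ from $\partial P_N'$ to itself are uniformly bounded. For $N\ne N'$ the distance from $P_N'$ to $P'_{N'}$ is $\gtrsim2^{-\min(N,N')}$. By H\"older's inequality, the block from $\partial P'_{N'}$ to $\partial P'_N$ has norm
$$\lesssim2^{(n-1)(\min(N,N')-N/p-N'/p')}\le2^{-|N-N'|/\max(p,p')}.$$
These blocks sum to a bounded operator. The boundary of the outer cube is at positive distance from the rest of $\partial\Omega$, and its diagonal block is bounded by Lemma \ref{lem graph}. So the $K_\varepsilon$ are uniformly bounded on $L^p(\sigma)$.

Finally, take a ball centred on $\partial P_N'$ of radius $t=2^{-N}$, and take $\delta=c/2$. By Lemma \ref{lem plates}(iii), the left side of \eqref{wgl} for $\Sigma=\partial\Omega$ is $\gtrsim Nt^{n-1}$ when $N$ is large. Thus $\partial\Omega$ is not uniformly rectifiable.
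\end{proof}

\section{Boundedness of the double layer potential on uniform domains}

In this section $\Omega\subset\R^n$, $n\ge3$, is a uniform Ahlfors regular domain. The condition $n=3$ is needed only at the very end. For $x\in\partial\Omega$ and $0<r<\diam\Omega$ put
$$\theta(x,r)=\frac{|B(x,r)\setminus\Omega|}{|B(x,r)|}.$$
By \eqref{nbhd}, $\Omega$ is a chord-arc domain as soon as $\inf\theta>0$. We first show that the mechanism of Section 4 is impossible here: where $\theta$ is small, the normals cannot concentrate near one line.

\begin{lemma}\label{lem normals}
There are $\eta_0,c_0>0$ such that, if $\theta(x,r)\le\eta_0$, then for every unit vector $e$,
$$\int_{B(x,r)}\big(1-\langle\nu,e\rangle^2\big)\,d\sigma\ge c_0\,\sigma(B(x,r)).$$
\end{lemma}

\begin{proof}
Define $\eta\in(0,1/4)$ by $2\eta|B(0,3)|=|\{X\in B(0,3):X_n>1\}|$, and let $A'=6A+4$. Fix $y\in\partial^*\Omega\cap B(x,r/2)$. Then $\theta(y,s)\to1/2$ as $s\to0$. If $\eta_0$ is small enough, $\theta(y,s)<\eta$ for $r/(2A')\le s\le r/2$. Let $s=s(y)$ be the largest radius in $(0,r/2]$ with $\theta(y,s)=\eta$. Then $A's<r/2$ and $\theta(y,3s)<\eta$.

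Consequently each of the three sets
$$B(y,s)\setminus\Omega,\qquad\{X\in B(y,3s)\cap\Omega:\pm\langle X-y,e\rangle>s\}$$
has measure $\gtrsim s^n$. By \eqref{nbhd} they contain points $X_0$ and $X_\pm$, respectively, at distance at least $cs$ from $\partial\Omega$, where $0<c<1$. Join $X_-$ to $X_+$ by the curve given by uniformity. It lies in $B(y,(6A+3)s)$ and passes through a point $X_1$ for which $w=X_1-X_0$ is orthogonal to $e$.

Let $\rho=cs/(2A)$. Then $B(X_1,\rho)\subset\Omega$, whereas $B(X_0,\rho)$ is disjoint from $\Omega$. The translation inequality for functions of bounded variation gives
$$|B(X_0,\rho)|=\int_{B(X_0,\rho)}|\one_\Omega(X+w)-\one_\Omega(X)|\,dX\le\int_{B(y,A's)}|\langle\nu,w\rangle|\,d\sigma.$$
Here $|\langle\nu,w\rangle|\lesssim s(1-\langle\nu,e\rangle^2)^{1/2}$. By the Cauchy--Schwarz inequality and upper regularity,
$$\int_{B(y,A's)}\big(1-\langle\nu,e\rangle^2\big)\,d\sigma\gtrsim s^{n-1}\gtrsim\sigma(B(y,5A's)).$$
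The balls $B(y,A's(y))$ lie in $B(x,r)$ and cover $\partial^*\Omega\cap B(x,r/2)$. Sum over a disjoint subfamily given by Vitali's covering lemma, and use $\sigma(B(x,r/2))\gtrsim\sigma(B(x,r))$.
\end{proof}

\begin{lemma}\label{lem trunc}
Suppose that $K$ is bounded on $L^p(\sigma)$. Then for $x\in\R^n$ and $0<s<t$,
$$\int_{B(x,t)}|\langle\nu,k_{s,t}*\sigma\rangle|^{p'}d\sigma\lesssim t^{n-1}.$$
\end{lemma}

\begin{proof}
Let $F\subset\partial^*\Omega$ be tame and write $\sigma_F=\sigma|_F$. Let $B$ be a ball of radius $u$. For almost every $y\in B\cap F$,
\begin{align*}
g_u(y)&:=\lim_{\varepsilon\to0}k_{\varepsilon,u}*\sigma_F(y)\\
&\phantom{:}=R\one_{3B\cap F}(y)-\int_{3B}\Big(1-\chi\Big(\frac{y-z}u\Big)\Big)k(y-z)\,d\sigma_F(z).
\end{align*}
The last integral is $O(1)$. So \eqref{transpose} gives $\int_{B\cap F}|\langle\nu,g_u\rangle|^{p'}d\sigma\lesssim\sigma(3B)$. Use this for $B=B(x,t)$, and for a family of balls of radius $s$, centred in $B(x,t)$, which cover $B(x,t)$ and whose triples have bounded overlap. Since $k_{s,t}*\sigma_F=g_t-g_s$, we obtain the assertion with $\sigma_F$ in place of $\sigma$. As $F$ exhausts $\partial^*\Omega$, the functions $k_{s,t}*\sigma_F$ converge uniformly to $k_{s,t}*\sigma$.
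\end{proof}

For a measure $\mu$ define its rescalings by $\mu^{x,r}(E)=r^{1-n}\mu(x+rE)$. They satisfy
\begin{equation}\label{scale}
k_{s,t}*\mu^{x,r}(y)=k_{rs,rt}*\mu(x+ry).
\end{equation}
Let $\cM$ be the set of non-zero weak limits of sequences $\sigma^{x_j,r_j}$, with $x_j\in\R^n$ and $r_j\to0$, for which
\begin{equation}\label{thin}
r_j^{-n}|B(x_j,\rho r_j)\setminus\Omega|\to0\qquad\text{for every }\rho>0.
\end{equation}
Each $\mu\in\cM$ satisfies $\mu(B(x,r))\approx r^{n-1}$ for all $x\in\supp\mu$ and $r>0$, with uniform constants. In particular $|\supp\mu|=0$. By uniform lower regularity, weak convergence of the rescalings of $\sigma$, or of elements of $\cM$, implies local Hausdorff convergence of the supports. The class $\cM$ is stable under rescaling and, by a diagonal argument, under non-zero weak limits.

\begin{lemma}\label{lem conn}
For every $\mu\in\cM$ the set $\R^n\setminus\supp\mu$ is connected.
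\end{lemma}

\begin{proof}
Let $\Omega_j=(\Omega-x_j)/r_j$ and let $X,Y\notin\supp\mu$. For some $\delta>0$ and all large $j$, the balls $B(X,\delta)$ and $B(Y,\delta)$ miss $\partial\Omega_j$. By \eqref{thin} they eventually lie in $\Omega_j$. By uniformity, $X$ and $Y$ are joined by curves which stay in a fixed ball and at distance at least $\delta/(2A)$ from $\partial\Omega_j$. For large $j$ such a curve misses $\supp\mu$.
\end{proof}

The next lemma is proved in the appendix.

\begin{lemma}\label{lem cyl}
Let $\mu\in\cM$ with $0\in\supp\mu$, let $v_1,v_2\in\R^n$, and let $1<q<\infty$. Suppose that
$$\sup_{0<s<1}\int_{B(0,1)}|k^{v_i}_{s,1}*\mu|^q\,d\mu<\infty,\qquad i=1,2.$$
Then some element of $\cM$ is invariant under translation by all vectors in the span of $v_1$ and $v_2$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm3}]
The implication (ii)$\Rightarrow$(iii) is in \cite{DJ}, and (iii)$\Rightarrow$(i) follows from Theorem A and \eqref{KR}. Suppose that (i) holds and (ii) fails.

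{\bf Step 1: a limit of the normals.} There are balls with $\theta_j=\theta(x_j,t_j)\to0$. Here $\theta_j>0$ because $\partial^*\Omega$ is dense in $\partial\Omega$. The radii $r_j=\theta_j^{1/(2n)}t_j$ tend to zero and satisfy \eqref{thin}. Put $\sigma_j=\sigma^{x_j,r_j}$ and $\nu^j(y)=\nu(x_j+r_jy)$. Along a subsequence,
$$\sigma_j\rightharpoonup\mu\in\cM,\qquad(\nu^j\otimes\nu^j)\,\sigma_j\rightharpoonup M\mu,$$
where $M(y)$ is a symmetric non-negative matrix of trace one for $\mu$-a.e. $y$.

Let $y\in\supp\mu$, and let $\rho>0$ satisfy $\mu(\partial B(y,\rho))=0$. Choose $y_j\in\supp\sigma_j$ with $y_j\to y$. By \eqref{thin}, for large $j$ Lemma \ref{lem normals} applies to the ball corresponding to $B(y_j,\rho)$. In the limit,
$$\int_{B(y,\rho)}\big(1-\langle Me,e\rangle\big)\,d\mu\ge c_0\,\mu(B(y,\rho))\qquad(|e|=1).$$
Fix a Lebesgue point $y_0\in\supp\mu$ of $M$, and put $M_0=M(y_0)$. All eigenvalues of $M_0$ are at most $1-c_0$ and their sum is one. Hence $M_0$ has rank at least two.

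{\bf Step 2: two fixed directions.} The functions $k_{s,t}*\sigma_j$ converge locally uniformly to $k_{s,t}*\mu$. So Lemma \ref{lem trunc}, \eqref{scale} and H\"older's inequality give
\begin{equation}\label{matrix}
\Big|\int\langle M\Phi,k_{s,t}*\mu\rangle\,d\mu\Big|\lesssim t^{(n-1)/p'}\|\Phi\|_{L^p(\mu)}
\end{equation}
for all $0<s<t$ and all continuous vector fields $\Phi$ compactly supported in an open ball of radius $t$.

Choose $\rho_j\to0$ such that $\mu^{y_0,\rho_j}\rightharpoonup\mu'$. Then $\mu'\in\cM$ and $0\in\supp\mu'$. The corresponding rescalings of $M\mu$ converge to $M_0\mu'$. Inequality \eqref{matrix} is invariant under rescaling and passes to weak limits, so it holds for $M_0$ and $\mu'$.

Take $w_1,w_2$ such that $v_1=M_0w_1$ and $v_2=M_0w_2$ are linearly independent, and test with $\Phi=\varphi w_i$ for scalar functions $\varphi$. By duality, $\mu'$ satisfies the hypothesis of Lemma \ref{lem cyl} with $q=p'$.

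{\bf Step 3: conclusion.} By Lemma \ref{lem cyl}, the support of some element of $\cM$ contains a two-dimensional plane. In $\R^3$ this plane separates the space. The complement of the support is dense, so it meets both sides. This contradicts Lemma \ref{lem conn}.
\end{proof}

\begin{remark}
For $n\ge4$ the same proof shows that, if $K$ is bounded and $\Omega$ is not a chord-arc domain, then some element of $\cM$ is invariant along a two-dimensional plane. This is no longer a contradiction.
\end{remark}

\section{Appendix: reflectionless measures}

Here we prove Lemma \ref{lem cyl}. The passage to a reflectionless measure and the use of an extremal one follow the approach of \cite{JN}, applied to one direction at a time.

For $\mu\in\cM$, $v\in\R^n$, $X\notin\supp\mu$ and $\varphi\in C_c^1(\R^n)$, define
$$H^v_\mu(X,\varphi)=\lim_{s\to0,\ t\to\infty}\int\varphi(x)\big(k^v_{s,t}*\mu(X)-k^v_{s,t}*\mu(x)\big)\,d\mu(x).$$
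To see that the limit exists, let $s'<s<\min(1,\frac12\dist(X,\supp\mu))$. Then $k^v_{s',s}*\mu(X)=0$. By oddness and upper regularity,
$$\Big|\int\varphi\,(k^v_{s',s}*\mu)\,d\mu\Big|=\frac12\Big|\iint k^v_{s',s}(x-y)\big(\varphi(x)-\varphi(y)\big)\,d\mu(x)\,d\mu(y)\Big|\le C_{v,\varphi}\,s.$$
By \eqref{grad}, increasing $t$ changes the defining integral by at most $C_{v,\varphi,X}/t$. So the limit exists, with an error $O(s+1/t)$ which is uniform in $\mu$. It follows that
\begin{equation}\label{cont}
H^v_{\mu_j}(X,\varphi)\to H^v_\mu(X,\varphi)\quad\text{if }\mu_j\rightharpoonup\mu\text{ in }\cM\text{ and }X\notin\supp\mu.
\end{equation}

Call $\mu\in\cM$ \emph{$v$-reflectionless} if
\begin{equation}\label{refl}
H^v_\mu(X,\varphi)\int\psi\,d\mu=H^v_\mu(X,\psi)\int\varphi\,d\mu
\end{equation}
for all $X\notin\supp\mu$ and $\varphi,\psi\in C_c^1(\R^n)$. By \eqref{scale} and \eqref{cont}, this property is preserved by rescaling and by non-zero weak limits. For such $\mu$ there is a function $h_\mu$ on $\R^n\setminus\supp\mu$ with $H^v_\mu(X,\varphi)=h_\mu(X)\int\varphi\,d\mu$. It satisfies $h_{\mu^{x,r}}(X)=h_\mu(x+rX)$ and, by dominated convergence,
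$$h_\mu(X)-h_\mu(Y)=\int\langle v,k(X-y)-k(Y-y)\rangle\,d\mu(y).$$
Thus $h_\mu$ is harmonic outside $\supp\mu$. Since $|\supp\mu|=0$, it also defines a locally integrable function on $\R^n$, and in the sense of distributions
\begin{equation}\label{lap}
\Delta h_\mu=\omega\,\partial_v\mu.
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem cyl}]
{\bf Step 1: a reflectionless measure.} Along a sequence $s\to0$, the functions $k^{v_i}_{s,1}*\mu$ converge weakly in $L^q(\mu|_{B(0,1)})$ to functions $g_i$. Let $y\in B(0,1)\cap\supp\mu$ be a Lebesgue point of both $g_1$ and $g_2$. Choose $\rho_j\to0$ such that $\mu_j=\mu^{y,\rho_j}\rightharpoonup\mu_\infty\in\cM$.

Fix $X\notin\supp\mu_\infty$ and $\varphi\in C^1_c(\R^n)$. In the definition of $H^{v_i}_{\mu_j}$, stopping at $t=1/\rho_j$ causes an error $O(\rho_j)$. Put $a_j=\lim_{s\to0}k^{v_i}_{s,1/\rho_j}*\mu_j(X)$. By \eqref{scale}, for large $j$,
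\begin{align*}
H^{v_i}_{\mu_j}(X,\varphi)&=a_j\int\varphi\,d\mu_j-\int\varphi(x)\,g_i(y+\rho_jx)\,d\mu_j(x)+O(\rho_j)\\
&=\big(a_j-g_i(y)\big)\int\varphi\,d\mu_j+o(1).
\end{align*}
The coefficient $a_j-g_i(y)$ does not depend on $\varphi$. So for $\mu_j$ the two sides of \eqref{refl} differ by $o(1)$. By \eqref{cont}, $\mu_\infty$ is both $v_1$-reflectionless and $v_2$-reflectionless.

{\bf Step 2: an extremal measure.} Let $\mathcal N\subset\cM$ be a non-empty class of $v$-reflectionless measures which is stable under rescaling and non-zero weak limits. We claim that $\partial_v\lambda=0$ for some $\lambda\in\mathcal N$.

The measures $\lambda\in\mathcal N$ with $\dist(0,\supp\lambda)=1$ form a non-empty, sequentially compact set. The map $\lambda\mapsto h_\lambda(0)$ is continuous on it, by \eqref{cont} with a fixed $\varphi\ge0$ equal to $1$ on $B(0,2)$. Let $\lambda$ be a maximiser. If $X\notin\supp\lambda$ and $r=\dist(X,\supp\lambda)$, then $\lambda^{X,r}$ belongs to the same set, and hence
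$$h_\lambda(X)=h_{\lambda^{X,r}}(0)\le h_\lambda(0).$$
By Lemma \ref{lem conn} and the strong maximum principle, $h_\lambda$ is constant outside $\supp\lambda$, hence almost everywhere. The claim follows from \eqref{lap}.

{\bf Step 3: two directions.} Apply the claim with $v=v_1$ to the class of all measures in $\cM$ which are both $v_1$-reflectionless and $v_2$-reflectionless. This class is non-empty by Step 1. We find that its subclass defined by $\partial_{v_1}\lambda=0$ is non-empty. The subclass is again stable under rescaling and non-zero weak limits, so the claim applies to it with $v=v_2$. We obtain $\lambda\in\cM$ with $\partial_{v_1}\lambda=\partial_{v_2}\lambda=0$, as required.
\end{proof}

\end{document}
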